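\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cT}{{\mathcal T}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Persistent spiral attractors]{Persistent spiral attractors of
three-dimensional flows and their statistical stability}
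\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Shilnikov saddle-focus can lie persistently inside a
strange attractor of a three-dimensional flow. For an open set of
one-parameter families of vector fields, and for a set of parameters
of almost full measure, a trapping region around the saddle-focus
carries a unique physical measure. This measure is ergodic, hyperbolic
and SRB, its basin has full volume in the region, its support contains
the equilibrium, and it depends continuously on the parameter in that
set. This establishes for flows what Pacifico, Rovella and Viana, and
later Ara\'ujo and Pacifico, obtained for one-dimensional models. The
same criterion yields statistically stable contracting Lorenz
attractors without Rovella's eigenvalue gap. Neither an invariant
foliation nor a dominated splitting is used.
\end{abstract}

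\maketitle
\tableofcontents

\section{Introduction}

A chaotic flow $\phi_t$ is best described through its time averages.
The \emph{basin} of an invariant probability measure $\mu$ is
\[
B(\mu)=\Big\{p:\frac1T\int_0^T\delta_{\phi_tp}\,dt\to\mu
\text{ in the weak$^*$ topology}\Big\},
\]
and $\mu$ is \emph{physical} when $B(\mu)$ has positive volume. For a
given attractor one asks whether such a measure exists, whether it
describes almost every orbit, and whether it is \emph{statistically
stable}, that is, depends continuously on the vector field.

In dimension three, consider attractors which contain a hyperbolic
equilibrium with a one-dimensional unstable manifold. Generically the
equilibrium is of one of three kinds. The first is that of the Lorenz
attractor. It is the only kind found in robust attractors \cite{MPP},
whose physical measures were built in \cite{APPV}. The second is the
contracting saddle of Rovella \cite{Ro}, whose attractors survive on
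parameter sets of positive measure. Their ergodic theory
\cite{Me,AS} rests on a gap between the two negative eigenvalues,
which provides a smooth stable foliation and hence a one-dimensional
quotient. Araujo \cite{Ar} proposed a criterion for statistical
stability in these two cases, based on expansiveness and on the entropy
formula along a continuous center-unstable bundle. In the second case
stability can only hold along a non-open set of systems \cite{AK}.

The third kind is the \emph{saddle-focus}, whose stable eigenvalues
are not real. Shilnikov \cite{Sh} discovered its chaotic behavior, and
\emph{spiral attractors} containing it have been observed numerically
since Arneodo, Coullet and Tresser \cite{ACT}. Here there is no
center-unstable bundle. The return map has infinitely many folds
accumulating on a line of discontinuity, and in the dissipative case
sinks appear under small perturbations of a homoclinic loop \cite{OS}.
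It is therefore not clear that an attractor containing the equilibrium
can occur with positive probability. Pacifico, Rovella and Viana
\cite{PRV} proved this for a one-dimensional model with infinitely many
critical points, and Ara\'ujo and Pacifico \cite{AP09} obtained
physical measures and statistical stability for that model. The
corresponding theorem for flows was announced in \cite{PRV}, but to our
knowledge no proof has appeared. The persistent attractors found near
saddle-focus loops \cite{PR,Ho}, and recently in the R\"ossler system
\cite{Ca}, are suspensions of small H\'enon-like attractors and do not
contain the equilibrium. The wild spiral attractor of Turaev and
Shilnikov \cite{TS} requires dimension at least four.

We prove the theorem for three-dimensional flows, together with
uniqueness of the physical measure, the full basin property and
statistical stability. It follows from a criterion on the return map
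which treats all kinds of equilibrium alike.

The overall scheme is that of Benedicks and Carleson \cite{BC}, as
developed in \cite{MV,WY}: orbits near a fold are bound to critical
orbits, bad parameters are excluded by large deviations, and strong
dissipation keeps the number of critical orbits small. Those theorems
require bounded derivatives and finitely many folds, so we do not use
them and give a complete argument instead. We define criticality by the
behavior of a single tangent vector, in the spirit of \cite{PRH,Ta}.
The treatment of the basin follows an idea of Benedicks and Viana
\cite{BV}, and the construction of the measure follows \cite{BY,ABV}.
Statistical stability for H\'enon maps is due to Alves, Carvalho and
Freitas \cite{ACF}.

Like those of \cite{Ro,PRV}, our families are geometric models and
their perturbations. They are strongly dissipative, and away from the
equilibrium they are close to a piecewise affine Lorenz model. We make
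no claim about any particular polynomial vector field.

\subsection{Statements of the results}

\subsubsection{Preliminary definitions}

Families $(G_a)$ of vector fields are $C^\infty$, jointly in the
parameter $a$ and the point of $\RR^3$. A bounded open set $U$ is a
\emph{trapping region} if $\phi_t(\overline U)\subset U$ for $t>0$. An
invariant measure is \emph{hyperbolic} if the flow direction carries
its only zero Lyapunov exponent, and \emph{SRB} if it has a positive
exponent and absolutely continuous conditional measures on unstable
manifolds.

\begin{definition}\label{def:stoch}
Let $U$ be a trapping region for a family $(G_a)$, containing a
hyperbolic equilibrium $\sigma_a$. The family has a \emph{statistically
stable singular attractor over} a compact parameter set $E$ if there
are probability measures $\mu_a$, $a\in E$, such that
\begin{enumerate}[(i)]
\item $\mu_a$ is an ergodic hyperbolic SRB measure for $G_a$;
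\item $\Leb(U\setminus B(\mu_a))=0$;
\item $\sigma_a\in\supp\mu_a$;
\item $a\mapsto\mu_a$ is weak$^*$ continuous on $E$.
\end{enumerate}
\end{definition}

In particular $\mu_a$ is the only physical measure in $U$, there are no
sinks in $U$, and $\supp\mu_a$ is a transitive set containing the
equilibrium.

\subsubsection{The criterion}

Let $C_0\ge10$, let $\theta,\delta,b>0$ be small, and let
$a\in[\theta,4\theta]$. Suppose that there is a cross-section with
coordinates $|x|,|y|<2$, depending smoothly on $a$, such that
$\{x=0\}\subset W^s(\sigma_a)$. Suppose that the points with
$0<|x|<5/4$ return to it after a time $O(1+|\log|x||)$, by an injective
first return map
\[
f_a(x,y)=\big(X(a,x,y),\,bY(a,x,y)\big).
\]
Suppose also that $U$ contains
$\Sigma=\{|x|\le1+\theta/2,\ |y|\le1\}$ and that every forward orbit in
$U\setminus W^s(\sigma_a)$ meets $\Sigma$. We call the family
\emph{admissible} if, in addition, the following conditions hold.
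\begin{enumerate}[(H1)]
\item On $\{|x|\ge\delta^2\}$ we have
$\|X-(2-a)x+\sgn x\|_{C^4}\le b$ and $\|Y\|_{C^4}\le C_0$.
\item For $0<\pm x\le2\delta$ and $t=-\log|x|$ we have
\[
(X,Y)=(X_\pm(a),Y_\pm(a))+(\tilde X,\tilde Y)(a,t,y),
\qquad\|X_\pm\pm1\|_{C^4}\le b,\quad\|Y_\pm\|_{C^4}\le C_0.
\]
There is a locally Lipschitz \emph{amplitude} $A(a,t)$ with
$|x|^{C_0}\le A\le|x|^{1/C_0}$, $|\partial_t\log A|\le C_0$ and
$|\partial_a\log A|\le C_0t$, such that
\[
|\partial_a^i\partial_t^j\partial_y^k(\tilde X,\tilde Y)|\le C_0t^iA
\quad(i+j+k\le4),
\qquad|\tilde X_t|+|\tilde X_{tt}|\ge A/C_0.
\]
\item $|\det Df_a|\ge b|x|^{C_0}/C_0$.
\end{enumerate}
Condition (H2) allows infinitely many folds, provided they are
quadratic, and allows the derivative to be unbounded or to tend to zero
at $x=0$.

\begin{maintheorem}\label{thm:A}
Let $C_0\ge10$ and $\epsilon>0$. Choose $\theta$, then $\delta$, then
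$b$ sufficiently small, and put $I=[2\theta,3\theta]$. Every admissible
family has a statistically stable singular attractor over a compact set
$E\subset I$ with $|E|\ge(1-\epsilon)|I|$.
\end{maintheorem}

\subsection{Application to spiral attractors}

\begin{maintheorem}\label{thm:B}
Let $\lambda,\omega,\epsilon>0$ and let $\rho>0$ be irrational. There is
a family $(G_a)_{a\in[0,1]}$ with a trapping region containing a
saddle-focus with eigenvalues $\lambda$ and $\lambda(-\rho\pm i\omega)$,
such that every $C^\infty$-close family has a statistically stable
singular attractor over a set of measure at least $1-\epsilon$.
\end{maintheorem}

The Shilnikov case is $\rho<1$. Irrationality is used only to linearize
the perturbed families near the equilibrium.

\subsection{Application to contracting Lorenz attractors}

For real eigenvalues $\lambda_2<\lambda_3<0<\lambda_1$, the saddle is
contracting when $\lambda_1+\lambda_3<0$. Rovella's construction also
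requires $\lambda_2<\lambda_3-3\lambda_1$. No such gap is needed for
persistence.

\begin{maintheorem}\label{thm:C}
The conclusion of Theorem~\ref{thm:B} holds for a saddle with arbitrary
non-resonant real eigenvalues $\lambda_2<\lambda_3<0<\lambda_1$.
\end{maintheorem}

\subsection{Organization of the text}

Section~\ref{sec:families} deduces Theorems~\ref{thm:B}
and~\ref{thm:C} from Theorem~\ref{thm:A}. The set $E$ is constructed in
Section~\ref{sec:parameters}. Items (i)--(iii) of
Definition~\ref{def:stoch} are proved in Section~\ref{sec:physical},
and item (iv) in Section~\ref{sec:stability}.

\section{The spiral and contracting Lorenz families of attractors}
\label{sec:families}

\subsection{The local model}

Rescale time so that the positive eigenvalue is $1$, and identify the
stable plane with $\mathbb C$. For a focus let $B$ be multiplication by
$-\rho+i\omega$. For a real saddle let
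$B=\operatorname{diag}(-\rho,-\rho')$ with $\rho<\rho'$. Put
$V(w)=\varphi(w)Bw-(1-\varphi(w))w$, where $0\le\varphi\le1$ is smooth,
equals $1$ near $0$ and vanishes for $|w|\ge1/2$. All solutions of
$\dot w=V(w)$ tend to $0$. Let $W_0$ be the solution equal to $e^{-t}$
for $t\le0$.

In the real case $W_0$ is real and $W_0'<0$. In the case of a focus,
apply Sard's theorem to the tangent direction of $W_0$. For almost every
small $c$ the function $\re W_0+c\im W_0$ has only nondegenerate
critical points. After conjugating $V$ by the shear
$w\mapsto w+c\im w$, we may assume this for $\re W_0$, and still
$V(w)=-w$ for $|w|\ge1$. For large $t$ the function $\re W_0$ is a
nonzero multiple of $e^{-\rho t}$ in the real case, and of
$e^{-\rho t}\cos(\omega t+\text{const})$ for a focus.

Let $W(t,y)$ be the solution equal to $e^{-t}(1+iy_0y)$ for $t\le0$.
If $y_0>0$ is small, then continuity for bounded $t$ and linearity for
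large $t$ give, for $t\ge0$, $|y|\le2$ and $k\le4$,
\begin{equation}\label{eq:W}
|D^kW|\le Ce^{-\rho t},\qquad
|\re W_t|+|\re W_{tt}|\ge e^{-\rho t}/C,\qquad
|\det DW|\ge e^{-Ct}/C.
\end{equation}

\subsection{The return map}

In the box $|x|,|\re w|,|\im w|\le2$ take
\[
\dot x=x,\qquad\dot w=\delta^2V(w/\delta^2),
\]
with cross-section $\{w=2(1+iy_0y)\}$. The point $(x,y)$ of the section
leaves the box through the face $\{x=\pm2\}$ at
$w=\delta^2W(\log(\delta^2/|x|),y)$, which is $|x|(1+iy_0y)$ when
$|x|\ge\delta^2$. Lead the two exit faces back to the section along
tubes with affine transition maps, as in the geometric Lorenz flow
\cite[Chapter 3]{AP10}, so that
\begin{equation}\label{eq:model}
f_a(x,y)=\Big(\sgn x\cdot\big((2-a)\re w-1\big),\
b\big(\sgn x+\tfrac14\im w\big)\Big).
\end{equation}
Both branches preserve orientation and their images are disjoint. The
image of $\Sigma\setminus\{x=0\}$ is relatively compact in the interior
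of $\Sigma$. So, as for the Lorenz flow, the closure of the forward
orbit of $\Sigma$ has a trapping neighborhood $U$ in which every orbit
meets the interior of $\Sigma$ or tends to the equilibrium.

Let $A=|x|$ for $|x|\ge\delta^2$, and $A=\delta^2(|x|/\delta^2)^\rho$
otherwise. By \eqref{eq:W} and \eqref{eq:model}, conditions (H1)--(H3)
hold with a constant $C_0$ independent of $\theta,\delta,b$.

\subsection{Openness}

Fix $\theta,\delta,b$ as required by Theorem~\ref{thm:A} for the
constant $2C_0$. The eigenvalues are non-resonant. By the linearization
theorem with parameters \cite{Tk,IY}, every sufficiently close family
is linear near the equilibrium in coordinates which are $C^6$, also in
$a$, and $C^6$-close to the original ones. Change coordinates slightly
on the section so that the local stable manifold meets it in $\{x=0\}$.

For $|x|$ bounded below, the new return map is $C^4$-close to
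\eqref{eq:model}. For small $|x|$ it is a composition of three maps.
The first is a regular transition $(x,y)\mapsto(xu,w)$ with $u\ne0$.
The second is the linear passage
$(xu,w)\mapsto e^{(t-\log|u|+\mathrm{const})B(a)}w$, where $B(a)$ is the
stable block divided by the unstable eigenvalue. The third is another
regular transition. Both regular transitions are $C^5$-close to those
of the model.

In the definition of $A$ replace $\rho$ by the weakest contraction rate
$\rho(a)$ of $B(a)$. Since $B(a)$ has distinct eigenvalues, each
derivative in $a$ costs at most a factor of order $t$, and derivatives
in $t$ or $y$ cost bounded factors. The leading term of $\tilde X$ is
again a multiple of $e^{-\rho(a)t}$ or of
$e^{-\rho(a)t}\cos(\omega(a)t+\text{const})$, with coefficient close to
that of the model. Hence all close families are admissible with
constant $2C_0$. Reparametrizing $I$ as $[0,1]$ gives
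Theorems~\ref{thm:B} and~\ref{thm:C}.

\section{Abundance of good parameters}\label{sec:parameters}

\subsection{Conventions}

Write $\theta=\beta^3$ and $\alpha=\beta^2$. The small constants are
chosen in the order $\beta,c_0,\delta,b$, where $c_0$ is introduced
below. The letters $C,c$, and the constants implicit in $O(\cdot)$,
depend only on $C_0$. Put
\begin{gather*}
K=e^{6C_0^2},\qquad\kappa=\frac1{4C_0},\qquad
n_0=\Big\lfloor\frac{\log(1/\delta)}{C_0}\Big\rfloor,\qquad
L=\big\lceil(\log(1/b))^{2/3}\big\rceil,\\
m(n)=\lceil n/L\rceil,\qquad\Delta_n=2^{-n}e^{-\beta n},\qquad
\eta_n=e^{-n/\beta}.
\end{gather*}
When an integer $n\ge n_0$ is under discussion we write $m=m(n)$ and
$r=e^{-\theta n}$. The letter $Q$ denotes any factor of the form
$n^CC^m$, so that $Q\le r^{-1/10}$. A quantity is \emph{negligible} if
it is $O(e^{Cn}\eta_n)$. In particular $b^m$ is negligible, and
negligible quantities are smaller than $e^{-10n}$.

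Let $F(a,z)=(a,f_a(z))$. We write points as $\zeta=(a,z)$ with
$z=(x,y)$, and tangent vectors as $v=(\dot a,\dot z)$. Subscripts denote
iterates under $F$ and $DF$. We often write $f$ for $f_a$. The
\emph{zone} is $\{0<|x|<\delta\}$, and $\ell(z)=\log^+(\delta/|x|)$.
Since $e^\ell\ge|x|^{-1/2}$ for $|x|\le\delta^2$, (H1) and (H2) give
\begin{equation}\label{eq:step}
\|Df\|\le2e^{C_0\ell},\qquad
\|D^k(X,Y)\|\le2C_0e^{C_0\ell}\ \ (k\le4),\qquad
|\det Df|\le Cbe^{2C_0\ell}.
\end{equation}
The chain rule then gives the following \emph{crude bounds}. If
$\sum_{i<j}\ell(z_i)=O(j)$, the maps $F^j$ and $b^{-j}\det Df^j$ have
$C^3$ norm at most $C^j$ on the ball of radius
$C^{-j}\min_{i<j}|x_i|$ about $\zeta$. Also,
\begin{equation}\label{eq:deep}
t\ge C_0n\implies A\le\Delta_n;\qquad
\text{in particular } A\le\Delta_{n_0}\text{ in the zone.}
\end{equation}

A vector is \emph{horizontal} if $|\dot y|\le\sqrt b\,|\dot x|$ and
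$|\dot a|\le\eta_1|\dot z|$. Where $|x|\ge\delta^2$, the map $DF$
preserves horizontal vectors and multiplies $|\dot z|$ by at least
$2e^{-3\theta}$. Lengths of curves are measured in the variable $z$.

\subsection{Good orbits}

Let $w_j=Df^j(z)e_1$, where $e_1=(1,0)$. Consider the condition
\begin{equation}\label{eq:G}\tag{$G_n$}
|w_n|\ge2^ne^{-\alpha n},\qquad
\sum_{i<n}\ell(z_i)\le\alpha n,\qquad
\min_{i<n}|x_i|\ge c_0e^{-\alpha n}.
\end{equation}
A point is \emph{$n$-good} if it satisfies $(G_1),\dots,(G_n)$. It is
\emph{weakly $n$-good} if it does so with $2\alpha$ in place of $\alpha$.

\begin{lemma}\label{le:shadow}
Let $n\ge\beta n_0/2$ and let $\zeta$ satisfy \eqref{eq:G} with
$2\alpha$ in place of $\alpha$. Suppose that $k\le n$ and
$|\zeta_j'-\zeta_j|\le\epsilon'\le e^{-4\alpha n}$ for $j<k$. Then
$|\log(x_j'/x_j)|\le e^{3\alpha n}\epsilon'$ for $j<k$. Moreover, for
$i\le j\le k$,
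\begin{gather*}
\|DF^{j-i}(\zeta_i)\|\le2^{j-i}e^{C\alpha n},\qquad
|\zeta_j'-\zeta_j|\le2^{j-i}e^{C\alpha n}|\zeta_i'-\zeta_i|,\\
\|DF^{j-i}(\zeta_i')-DF^{j-i}(\zeta_i)\|\le2^{j-i}e^{C\alpha n}\epsilon'.
\end{gather*}
\end{lemma}

\begin{proof}
The first claim follows from the lower bound on $|x_j|$. So the segments
$[\zeta_j,\zeta_j']$ avoid $\{x=0\}$, and the maxima of $\ell$ on them
add up to at most $2\alpha n+1$. Now use \eqref{eq:step} and the mean
value theorem at each step. For the last inequality, expand the
difference of the two products as a telescoping sum.
\end{proof}

By induction on $k$, the lemma also shows that an orbit which starts
close enough stays close. We use this without further comment.

For a weakly $n$-good point $z$, define near $z$ the functions
\[
\xi_j=\langle f^j,w_j/|w_j|\rangle,\qquad
\chi_j=\partial_y\xi_j/\partial_x\xi_j,
\]
where the vector $w_j$ is held fixed.

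\begin{lemma}\label{le:good}
At a weakly $n$-good point $z$, for $i\le j\le n$:
\begin{enumerate}[(a)]
\item $|\chi_j|+|\nabla\chi_j|\le C$ and $|\chi_j-\chi_i|\le C(Cb)^i$;
\item $Df^ju=(u^x+\chi_ju^y)w_j+O((Cb)^j|u|)$ for all $u=(u^x,u^y)$;
\item if $z$ is within $\theta$ of $(\pm1,0)$ and $j\ge1$, then
$\partial_af^j(z)=\tau_jw_j+O(e^{C\alpha j})$ with $1/3\le|\tau_j|\le2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\chi_0=0$ and
\[
\chi_{j+1}-\chi_j=
\frac{\det D(\xi_j,\xi_{j+1})}{\partial_x\xi_j\,\partial_x\xi_{j+1}}.
\]
At $z$ the denominator is $|w_j||w_{j+1}|\ge1$. The map
$(\xi_j,\xi_{j+1})$ factors through $f^j$, so the numerator contains the
factor $\det Df^j$. By the crude bounds, the quotient and its gradient
are $O((Cb)^j)$ at $z$. This gives (a). For (b), the component of
$Df^ju$ along $w_j$ is $\nabla\xi_j\cdot u$, and the normal component
has size $|u^y\det Df^j|/|w_j|$.

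For (c), write $\partial_af^j=\tau_jw_j+p_j$ with $p_j\perp w_j$. The
identity
\[
w_j\wedge\partial_af^j=\sum_{i=1}^j\det Df^{j-i}(z_i)\;
w_i\wedge\partial_af(z_{i-1})
\]
gives $|p_j|\le Ce^{C\alpha j}$. Since
$(\tau_{j+1}-\tau_j)w_{j+1}+p_{j+1}=Df\,p_j+\partial_af$, we get
$|\tau_{j+1}-\tau_j|\le C2^{-j}e^{C\alpha j}$. Choose $j_0$, depending
only on $C_0$, so that these bounds sum to less than $1/10$ over
$j\ge j_0$. For small $\theta$ the first $j_0$ iterates stay near
$(\pm1,0)$. There (H1) shows that $\tau_j$ is within $1/10$ of
$\mp(1-2^{-j})$ for $j\le j_0$.
\end{proof}

\subsection{Regular vectors and folds}

\begin{definition}
A vector $v$ at a point of $F^k(I\times\Sigma)$ is \emph{$k$-regular} if
\[
|\dot z_{-j}|\le K^j|\dot z|\quad\text{and}\quad
\sum_{i=1}^j\ell(z_{-i})\le j\log K\qquad(1\le j\le k).
\]
It is \emph{$n$-flat} if it is $m(n)$-regular and
$|\dot a|\le\eta_n|\dot z|$.
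\end{definition}

Regular stretches of an orbit can be concatenated. By \eqref{eq:step}, a
flat vector has slope $O(b)$, so it is horizontal. The next lemma is
where strong dissipation enters. A rough knowledge of the point
$\zeta_{-m}$ locates an $n$-flat vector on a surface with negligible
error.

\begin{lemma}\label{le:leaf}
Let $n\ge n_0$ and let $v$ be $n$-flat at $\zeta=(a,x,y)$. There is a
function $\psi$ on the $r$-ball about $(a,x)$ such that
\[
\psi(a,x)=y,\qquad|\psi_x|,|\psi_{xx}|,|\psi_a|\le1,\qquad
\|\psi\|_{C^3}\le Q,
\]
with the following property. Let $v'$ be $n$-flat at $\zeta'$, with
$(a',x')$ in this ball and $|\zeta_{-m}'-\zeta_{-m}|\le r$. Then
$y'-\psi(a',x')$ and $\dot y'/\dot x'-\psi_x(a',x')$ are negligible.
\end{lemma}

\begin{proof}
If $m=1$, then $b$ is negligible and we take $\psi\equiv y$. Let
$m\ge2$. Then $n>L$, so $|x_{-j}|\ge\delta K^{-m}\ge r^{1/4}$ for
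$1\le j\le m$, and the crude bounds apply to $F^m$ on the
$r^{1/2}$-ball about $\zeta_{-m}$. Normalize $|\dot z|=1$, put
$u=\dot z_{-m}$, and let $e\perp u$ be a unit vector. Define
\[
Z_j(a',s,s')=f_{a'}^j(z_{-m}+su+s'e),\qquad
u_j=\partial_sZ_j(a,0,0).
\]
The difference $u_j-\dot z_{j-m}$ is negligible. Hence
$|u_{m-j}|\le2K^j$ and $|u|\ge1/Q$, and $u_m$ has slope $O(b)$ and
length close to $1$.

By the inverse function theorem we can use the first coordinate of $Z_m$
in place of $s$, and write $Z_m=(x',\Upsilon(a',x',s'))$ with
$\|\Upsilon\|_{C^3}\le Q$. Here
$\partial_{s'}\Upsilon=\det D_{s,s'}Z_m/\partial_sZ_m^x$, so
$\partial_{s'}\Upsilon$ and its first derivatives are $O(Qb^m)$. Put
$\psi=\Upsilon(\cdot,\cdot,0)$. For $v'$ as in the statement,
\[
y'=\Upsilon(a',x',s'),\qquad
\dot y'=\Upsilon_x\dot x'+\Upsilon_{s'}\dot s'+\Upsilon_a\dot a',
\qquad|\dot s'|\le K^m|\dot z'|.
\]
This proves the last assertion.

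At $(a,0,0)$ we have the recursions
\begin{equation}\label{eq:wedge}
\begin{aligned}
u_{j+1}\wedge\partial_aZ_{j+1}
&=\det Df\cdot u_j\wedge\partial_aZ_j+u_{j+1}\wedge\partial_af,\\
u_{j+1}\wedge\partial_s^2Z_{j+1}
&=\det Df\cdot u_j\wedge\partial_s^2Z_j+u_{j+1}\wedge D^2f(u_j,u_j),
\end{aligned}
\end{equation}
with zero initial values. For $j=m-i$ the last terms are $O(bC^i)$,
because the second coordinate of $f$ carries the factor $b$. The later
determinants multiply them by $O((Cb)^{i-1})$. So both wedges are $O(b)$
at time $m$. They equal $u_m^x\psi_a$ and $(u_m^x)^3\psi_{xx}$. Thus
$\psi_x,\psi_{xx},\psi_a$ are $O(b)$ at the center and $O(b+Qr)$ on the
ball.
\end{proof}

Now let $v$ be $n$-flat at a point $\zeta$ of the zone. Assume that
$A>\Delta_n$, so that $t<C_0n$, and that $z_1$ is $m$-good. On the
$r$-ball $\cB$ about $(a,t)$ define, with $x'=\sgn(x)e^{-t'}$,
\[
\Gamma(a',t')=f_{a'}\big(x',\psi(a',x')\big),\qquad
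H=f_{a'}^m\circ\Gamma,\qquad
h=\langle H,w_m/|w_m|\rangle,
\]
where $w_m=Df_a^m(z_1)e_1$. The amplitude varies on $\cB$ by a factor
close to $1$. A \emph{neighbor} of $v$ is an $n$-flat vector $v'$ with
$xx'>0$, $(a',t')\in\cB$ and $|\zeta_{-m}'-\zeta_{-m}|\le r$.

\begin{lemma}\label{le:fold}
In this situation the following hold on $\cB$.
\begin{enumerate}[(a)]
\item For $j\le m$, the derivatives of $f_{a'}^j\circ\Gamma$ of order at
most $3$ are $O(Q)$. Those involving $t$ are $O(QA)$. Also
$|\Gamma_a|\le\theta$.
\item For a neighbor normalized by $\dot t'=1$, the differences
$z_{j+1}'-f_{a'}^j\Gamma(a',t')$, $j\le m$, and
$\dot z_{m+1}'-H_t(a',t')$ are negligible.
\item $|H_t|\le2|h_t|$ up to a negligible error.
\item If $|h_t|\le rA$ at the center, then $|h_{tt}|\ge cA$ on $\cB$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (a) follows from (H2), Lemma~\ref{le:leaf} and the crude bounds;
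note that $|\Gamma_a|\le C(b+tA)$. Item (b) follows from
Lemma~\ref{le:leaf}, since the derivatives of $F^{j+1}$ near $\zeta'$
are at most $e^{Cn}$. For (c), the vector $w'=Df_{a'}^m(\Gamma)e_1$ is
within $Qr$ of $w_m$, and $H_t\wedge w'$ is negligible because it
contains the factor $\det Df^m$.

For (d), fix the parameter and write $h_t=(\partial_x\xi_m)(\Gamma)\,g$,
with $g=\Gamma_t^x+\chi_m(\Gamma)\Gamma_t^y$. The first two
$t$-derivatives of $\psi$ are $O(\delta)$, and those of $\Gamma^y$ are
$O(bA)$. By Lemma~\ref{le:good}(a), at the center
\[
g=\tilde X_t+O(\delta A),\qquad g_t=\tilde X_{tt}+O(\delta A).
\]
So $|g|+|g_t|\ge A/(2C_0)$ there. Since $\partial_x\xi_m=|w_m|\ge1$ at
the center, the hypothesis gives $|g|\le rA$. Therefore
$|h_{tt}|\ge|g_t|-Q|g|\ge A/(3C_0)$ at the center. By (a), $h_{tt}$
varies by at most $QrA$ on $\cB$.
\end{proof}

\subsection{Critical vectors and bound periods}

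\begin{definition}\label{def:critical}
A vector $v$ at a point of the zone is \emph{$n$-critical} in two cases.
The first is $A\le\Delta_n$. The second is that $v$ is $n$-flat and,
when normalized by $\dot t=1$, satisfies
\[
|\dot z_{m(j)+1}|^2\le A\Delta_j\qquad
\text{for all $j\le n$ such that $\Delta_j<A$.}
\]
Let $E_n$ be the set of $a\in I$ such that, for each $j\le n$ and each
$j$-critical vector at a point $(a,z)$, the point $f_a(z)$ is $j$-good.
Let $E_\infty=\bigcap_nE_n$.
\end{definition}

An $n$-critical vector is $(n-1)$-critical, and every vector in the zone
is $n_0$-critical. A vector has \emph{level} $P$ if it is $P$-critical
but not $(P+1)$-critical.

A \emph{$(k,N)$-curve} is a $C^1$ arc in $I\times\Sigma$ whose tangent
vectors are horizontal and $k$-regular, and satisfy
$|\dot a|\le\eta_N|\dot z|$. It is a graph over the $x$-axis, of length
at most $3$. Properties of its points refer to their tangent vectors.

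\begin{lemma}\label{le:return}
Let $\gamma$ be a $(k,N)$-curve with $N\le Lk$, and consider its points
with $a\in E_N$.
\begin{enumerate}[(a)]
\item The $N$-critical ones form a set of length at most $Ce^{-\kappa N}$.
\item For $n_0\le P<N$, those of level $P$ are covered by at most
$e^{3\beta P}$ arcs $J\subset\gamma$. For each $J$ there is
$q\in[1,P]$ such that $F^qJ$ is a $(k+q,N)$-curve and, at every point of
$J$,
\[
|\dot z_q|\ge e^{2\kappa P}|\dot z_0|,\quad
\sum_{i<q}\ell(z_i)\le CP,\quad
\min_{i<q}|x_i|\ge e^{-CP},\quad
\min_{i\le q}|\dot z_i|\ge e^{-CP}|\dot z_0|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: localization.} Let $n=N$ in (a) and $n=P+1$ in (b). The
points with $A\le\Delta_n$ have $|x|\le\Delta_n^{1/C_0}$. This is enough
for (a), and such points do not occur in (b). Let $S$ be the set of the
remaining points in question. If it is nonempty, then $n>n_0$.
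Parametrize each side of $\gamma$ by $t$, and put $d=\sqrt{\Delta_n/A}$.
On $S$ we have $t<C_0n$, $d<1$ and
\begin{equation}\label{eq:xd}
|x|\,d\le(Ad^2)^{1/C_0}=\Delta_n^{1/C_0}\le2^{-n/C_0}.
\end{equation}
At points of $S$ the image $z_1$ is $(n-1)$-good, so
Lemma~\ref{le:fold} applies. Moreover,
\begin{equation}\label{eq:size}
|\dot z_{m+1}|\le QAd,\qquad\text{and in case (b) also}\quad
|\dot z_{m+1}|>Ad.
\end{equation}
Only the upper bound in (b) needs comment. If $A\le\Delta_P$, then
$d\ge1/2$ and we use Lemma~\ref{le:fold}(a),(b). Otherwise we use
$P$-criticality and $m(n)\le m(P)+1$.

Cut the range $t\le C_0n$ into intervals of length $r^2$, and keep those
which meet $S$. On such an interval $a$ varies negligibly. By
regularity, all its tangent vectors are neighbors of the one at a chosen
point of $S$. If $d<r^2$ at that point, then \eqref{eq:size} and
Lemma~\ref{le:fold}(b),(d) show that the points of $S$ in the interval
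lie within $Qd$ of it. In all cases, $S$ is covered by $e^{C\theta n}$
intervals of $t$-length at most $\min\{r^2,e^{C\theta n}d\}$, on each of
which $d$ and $|x|$ are constant up to a factor $2$. With \eqref{eq:xd}
this proves (a).

\emph{Step 2: the bound period.} For (b), subdivide these intervals into
arcs $J$ of $t$-length at most $de^{-\beta n}$. Keep those which contain
a point of $S$, and choose one such point as the center of $J$. At most
$e^{3\beta P}$ arcs are needed.

By Lemma~\ref{le:fold}(a),(b) and \eqref{eq:size}, along $J$ the vector
$\dot z_{m+1}$ varies by at most $QAde^{-\beta n}$. The point
$\zeta_{m+1}$ varies by at most $QAd^2e^{-\beta n}\le\Delta_n$, and the
points $\zeta_1,\dots,\zeta_m$ vary by at most $Qe^{-\beta n}$. By
Lemma~\ref{le:shadow}, the orbits of $J$ stay within
$e^{-\beta P+C\alpha P}$ of the central orbit up to time $P$.

At the center, Lemma~\ref{le:good}(a),(b) applied to $z_1$ gives
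$\dot z_{j+1}=(\dot x_1+\chi_m\dot y_1)w_j$ for $m\le j<P$, up to
negligible errors. Hence, by \eqref{eq:size},
\begin{equation}\label{eq:growth}
|\dot z_j|=2^je^{O(\alpha P)}Ad\qquad(m+1\le j\le P).
\end{equation}
By Lemma~\ref{le:shadow}, at these times the vectors $\dot z_j$ along
$J$ agree with the central ones up to a relative error
$e^{-\beta P/2}$. Sums of $\ell$ over intervals of times agree up to $1$.

\emph{Step 3: a regular time.} At the center, let $q$ maximize
\[
\Psi(j)=\log|\dot z_j|-2C_0\sum_{i<j}\ell(z_i),\qquad m+1\le j\le P.
\]
By \eqref{eq:growth} and goodness,
$\Psi(j)=\text{const}+j\log2+O(\alpha P)$. So $q\ge P-C\alpha P$. For
$m+1\le i<q$ put $\ell_{i,q}=\sum_{i\le j<q}\ell(z_j)$. Maximality and
\eqref{eq:step} give
\[
2C_0\ell_{i,q}\le\log\frac{|\dot z_q|}{|\dot z_i|}
\le(q-i)\log3+C_0\ell_{i,q}.
\]
Thus $|\dot z_i|\le|\dot z_q|$ and $\ell_{i,q}\le q-i$ at the center. On
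all of $J$ we get $|\dot z_i|\le2|\dot z_q|$ and $\ell_{i,q}\le q-i+1$.

By \eqref{eq:growth} and \eqref{eq:xd}, on $J$ we have
\[
\frac{|\dot z_q|}{|\dot z_0|}\ge
\frac{2^qe^{-C\alpha P}Ad^2}{|x|\,d}\ge
e^{-3\beta P}2^{P/C_0}\ge e^{2\kappa P}.
\]
For $i\le m$ we have $q-i\ge P/2$ and
$\ell_{i,q}\le\ell_{0,q}\le2C_0P$. By \eqref{eq:step}, also
$|\dot z_i|\le e^{3C_0^2P}|\dot z_0|\le K^{q-i}|\dot z_q|$. So the
tangent vectors of $F^qJ$ are $q$-regular, hence $(k+q)$-regular, and
the ratio $|\dot a|/|\dot z|$ has decreased. The bound on $|x_i|$
follows from $t\le C_0n$ and goodness. The bound on $|\dot z_i|$ follows
from $|\dot z_q|\le e^{CP}(|\dot z_i|+|\dot a|)$.
\end{proof}

\subsection{Large deviations along curves}

We now allow $k=\infty$ and $N=\infty$, with $\eta_\infty=0$.

\begin{proposition}\label{pr:LD}
Let $\gamma$ be a $(k,N)$-curve, contained in $\{|x|\ge\delta\}$ if
$k=0$. Put $N_j=\min\{N,L(k+j)\}$. There are sets $\cT_j\subset\gamma$,
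$j\ge0$, of length at most $C(j+1)e^{4\theta j-\kappa N_j}$, with the
following properties.
\begin{enumerate}[(a)]
\item At points of $\cT_j$, the vector $v_j$ is $(k+j)$-regular and
$N_j$-critical.
\item Let $n\ge1$ and $R>0$. Outside $\bigcup_{j<n}\cT_j$ and a set of
length at most $Cne^{4\theta n-\kappa R}$, the points of $\gamma$ with
$a\in E_N$ satisfy
\[
|\dot z_n|\ge2^ne^{-3\theta n-CR}|\dot z_0|,\qquad
\sum_{i<n}\ell(z_i)\le CR,\qquad\min_{i<n}|x_i|\ge e^{-CR}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We build a tree with root $\gamma$. A node at time $j$ is a
$(k+j,N)$-curve which is the $F^j$-image of an arc of $\gamma$. Its
\emph{free} children are the $F$-images of its parts in $\{x\ge\delta\}$
and in $\{x\le-\delta\}$. We assign to them the level $0$ and the
expansion $2e^{-3\theta}$. Its other children are the curves $F^qJ$ of
Lemma~\ref{le:return}(b) for $n_0\le P<N_j$, with level $P$ and
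expansion $e^{2\kappa P}$. The children account for all points of the
node with $a\in E_N$ and $x\ne0$, except the $N_j$-critical ones. Let
$\cT_j$ consist of the preimages in $\gamma$ of these critical points.

For a node, let $\Pi$ be the sum of the levels and $\Lambda$ the product
of the expansions along the branch leading to it. The sum of
$e^{\kappa\cdot\text{level}}/\text{expansion}$ over the children of any
node is at most
\[
e^{3\theta}+\sum_{P\ge n_0}e^{(3\beta-\kappa)P}\le e^{4\theta}.
\]
Hence $\sum e^{\kappa\Pi}/\Lambda\le(n+1)e^{4\theta n}$, where the sum
runs over the nodes of generation at most $n$. A subset of a node of
length $l$ has preimage of length at most $l/\Lambda$. So
Lemma~\ref{le:return}(a) gives the bound on $\cT_j$.

For (b), discard the preimages of the nodes of generation at most $n$
with $\Pi>R$. Discard also the preimages of the parts $\{|x|<e^{-R}\}$
of all nodes of generation at most $n$. Their total length is at most
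$Cne^{4\theta n-\kappa R}$. Any remaining point outside
$\bigcup_{j<n}\cT_j$ follows a branch with $\Pi\le R$ until a time at
least $n$. Combining the estimates of Lemma~\ref{le:return}(b) along
this branch gives the three inequalities.
\end{proof}

\subsection{Exclusion of parameters}

\begin{proposition}\label{pr:exclusion}
The set $E_\infty$ contains a compact set $E$ with
$|E|\ge(1-\epsilon)|I|$.
\end{proposition}

\begin{proof}
It suffices to show that $I\setminus E_\infty$ has outer measure less
than $\epsilon|I|$.

\emph{Step 1: the first $n_0$ iterates.} Let $o_i(a)$ be the $i$-th
iterate of $1$ under $x\mapsto(2-a)x-\sgn x$. Then $|o_i|\le1$, the
first three terms are close to $1$, and
$o_i'=-\sum_{j<i}(2-a)^{i-1-j}o_j$. So $|o_i'|\ge c(2-a)^i$ for
$i\ge1$. By induction, $o_i$ is monotone on each of at most $2^i$
intervals which cover $I$. Therefore the parameters with
$|o_i|<2c_0e^{-\alpha i}$ for some $i$ have measure at most
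$Cc_0/\alpha$. Choose $c_0$ so that this is less than $\epsilon|I|/2$.

Take any other parameter. By \eqref{eq:deep}, the image of a point of
the zone is within $C\Delta_{n_0}$ of $(\pm1,0)$. By (H1) its orbit
follows $\pm o_i$ within $Ce^{-\beta n_0}$ for $i\le n_0$. Since
$c_0e^{-\alpha n_0}>\delta$, it avoids the zone during this time and is
$n_0$-good. Thus $|I\setminus E_{n_0}|<\epsilon|I|/2$.

\emph{Step 2: few critical curves.} Fix $n>n_0$. We construct at most
$e^{C\theta n}$ curves $a\mapsto z^*(a)$, defined on subintervals of $I$
and of $C^2$ norm at most $Q$, with the following property. For every
$a\in E_{n-1}$ and every $n$-critical vector at a point $(a,z)$, one of
the curves satisfies
\begin{equation}\label{eq:follow}
|f_a^j(z^*(a))-z_{j+1}|\le e^{-\beta n/2}\qquad(0\le j\le n-1).
\end{equation}
Note that $z_1$ is $(n-1)$-good. If $A\le r^{-6}\Delta_n$, then by
Lemma~\ref{le:shadow} one of the two curves $z^*=(X_\pm,bY_\pm)$ will
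do.

For the remaining critical vectors $d=\sqrt{\Delta_n/A}<r^3$. Sort them
by the sign of $x$ and by the position of $(\zeta_{-m},t)$ in a grid
with cells of diameter $r^3$. There are at most $e^{C\theta n}$ classes.
In each class choose a representative, at $(\bar a,\bar t)$, and form
$\Gamma,H,h$. All members of the class are its neighbors. At the center
$|h_t|\le2r^3A$. By Lemma~\ref{le:fold}(a),(d), the equation $h_t=0$ has
a solution $t=t^*(a)$ in $\cB$ for $|a-\bar a|\le r^2$, whose first two
derivatives are $O(Q)$. Put $z^*(a)=\Gamma(a,t^*(a))$.

A member of the class at $(a,t)$ has $|h_t(a,t)|\le2Ad$. So
$|t-t^*(a)|\le Cd$. By Lemma~\ref{le:fold}(c), $H_t(a,t^*(a))$ is
negligible. Hence the left side of \eqref{eq:follow} is at most
$QAd\le Q\Delta_n^{1/2}$ for $j\le m$, and at most $QAd^2=Q\Delta_n$ for
$j=m$. Lemma~\ref{le:shadow} now gives \eqref{eq:follow}.

\emph{Step 3: the velocity of a critical curve.} Fix one of the curves.
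Call $a\in E_{n-1}$ \emph{relevant} if \eqref{eq:follow} holds for some
$n$-critical vector. For such $a$ the point $z^*(a)$ is weakly
$(n-1)$-good, by Lemma~\ref{le:shadow}. Write $z_j^*=f_a^j(z^*(a))$,
$\dot z_j^*=dz_j^*/da$ and $w_j=Df_a^j(z^*)e_1$.

The vector $\dot z_0^*$ is the sum of a vector of size $O(\theta)$ and,
for curves of the second kind, the vector $(t^*)'\Gamma_t$. The images
of the latter at times $m\le j\le n-1$ are negligible. So
Lemma~\ref{le:good} gives, at relevant parameters,
\begin{equation}\label{eq:velocity}
\dot z_j^*=(\tau_j+O(\theta))w_j+O(e^{C\alpha j}),\qquad
\tfrac13\le|\tau_j|\le2\qquad(m\le j\le n-1).
\end{equation}

\emph{Step 4: the measure estimate.} Put $n_1=\lfloor\beta n\rfloor$ and
$N=\lfloor\beta^{5/2}n\rfloor$, and note that $\alpha n_1\le\theta n$.
Cut the domain of the curve into intervals $J$ of length at most
$2^{-n_1}e^{-C_1\theta n}$, using as few as possible, and keep those
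containing a relevant parameter. Here $C_1$ is a large constant
depending only on $C_0$. By Lemma~\ref{le:shadow} and
\eqref{eq:velocity}, for $n_1/2\le j\le n_1$ the vectors $\dot z_j^*$
are constant along $J$ up to a small relative error, and have size
$2^je^{O(\theta n)}$. Sums of $\ell$ up to time $n_1$ are constant along
$J$ up to $1$.

Maximize $\Psi$ over $[n_1/2,n_1]$, as in Step 3 of
Lemma~\ref{le:return}. We find $q\in[n_1-C\theta n,n_1]$ such that
$\{(a,z_q^*):a\in J\}$ is a $(k,N)$-curve with $k\ge n_1/3$. Here we use
$|\dot z_q^*|^{-1}\le2^{-n_1/2}\le\eta_N$. Apply
Proposition~\ref{pr:LD} to this curve, with time $n-q$ and $R=N$. All
$N_j$ equal $N$. Pull the exceptional sets back to $J$, and sum over all
$J$ and all curves. We obtain a set of parameters of measure at most
\begin{equation}\label{eq:excluded}
e^{C\theta n-\kappa N}\le e^{-\kappa\beta^{5/2}n/2}.
\end{equation}

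For a relevant parameter outside this set,
\[
|\dot z_n^*|\ge2^ne^{-CN},\qquad\sum_{i<n}\ell(z_i^*)\le CN,\qquad
\min_{i<n}|x_i^*|\ge c_0e^{-CN}.
\]
Applying $DF$ once to \eqref{eq:velocity} with $j=n-1$ gives
$|\dot z_n^*|\le3|w_n|+O(e^{C\alpha n})$. Since $CN\le\alpha n/4$, the
point $z^*(a)$ satisfies \eqref{eq:G} with $\alpha/2$ in place of
$\alpha$. By \eqref{eq:follow} and Lemma~\ref{le:shadow}, every critical
image $z_1$ which follows it satisfies \eqref{eq:G}.

So \eqref{eq:excluded} bounds the outer measure of
$E_{n-1}\setminus E_n$. The sum over $n>n_0$ is less than
$\epsilon|I|/2$ when $\delta$ is small.
\end{proof}

\section{Existence and uniqueness of the physical measure}
\label{sec:physical}

Fix $a\in E$. From now on all vectors have $\dot a=0$. A horizontal
vector $v$ at $z$ is \emph{fair at time $n$} if
\[
|v_n|\ge2^ne^{-\beta n}|v|\quad\text{and}\quad
\sum_{i<n}\ell(z_i)\le\beta n.
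\]
It is \emph{fair} if this holds for all large $n$. Take $N=\infty$ and
$R=\alpha n$ in Proposition~\ref{pr:LD}. On a $(k,\infty)$-curve,
\begin{equation}\label{eq:fair}
\text{the points outside $\textstyle\bigcup_j\cT_j$ not fair at time $n$
have length at most }Cne^{-\kappa\alpha n/2}.
\end{equation}
So almost every point outside $\bigcup_j\cT_j$ is fair. If $k=\infty$,
the sets $\cT_j$ are null.

\subsection{Almost every orbit becomes fair}

\begin{proposition}\label{pr:aefair}
Lebesgue almost every $z\in\Sigma$ has an iterate at which $e_1$ is fair.
\end{proposition}

\begin{proof}
For $z$ outside the zone, call $k\ge1$ a \emph{breakdown time} if
$w_k=Df^k(z)e_1$ is $k$-regular and $Lk$-critical. Apply
\eqref{eq:fair} to segments parallel to $e_1$. By Fubini's theorem,
almost every $z$ outside the zone at which $e_1$ is not fair has a
breakdown time.

An $n$-good point has no breakdown time $k$ with $2k+1\le n$. Indeed,
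$|x_k|\ge c_0e^{-\alpha(k+1)}$ gives $A>\Delta_{Lk}$ at $z_k$.
Criticality would then give
$|x_k||w_{2k+1}|/|w_k|\le\Delta_{Lk}^{1/2}$, whereas goodness bounds the
left side below by $c_0C^{-k}$. Let $S_n$ be the set of $n$-good points
outside the zone at which $e_1$ is not fair. The bound on $\cT_j$ yields
\[
\Leb(S_n)\le\sum_{j\ge n/2}C(j+1)e^{4\theta j-\kappa Lj}
\le Ce^{-\kappa Ln/3}.
\]

Suppose that $e_1$ is fair at no iterate of $z$. Replacing $z$ by $f(z)$
if necessary, we may assume that $z$ is outside the zone. Preimages of
null sets are null. So we may also assume that the orbit is defined for
all times and that each iterate outside the zone has a breakdown time.

Let $T_0=0$. Given $T_i$, let $k_i$ be a breakdown time of $z_{T_i}$,
and put
\[
T_{i+1}=T_i+k_i+1,\qquad t_i=-\log|x_{T_i+k_i}|,\qquad
P_i=\max\{Lk_i,\lfloor t_i/C_0\rfloor\}.
\]
By \eqref{eq:deep} and $a\in E_\infty$, we have
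$z_{T_{i+1}}\in S_{P_i}$. Hence $k_{i+1}\ge P_i/2$ and
$P_{i+1}\ge LP_i/2$. It follows that $T_{i+1}\le4P_i/L$ and
\[
\sum_{j<T_{i+1}}\ell(z_j)\le\sum_{j\le i}(k_j\log K+t_j)\le CP_i.
\]
By (H3), $|\det Df|\ge b^2e^{-C_0\ell}$. Since $\log(1/b)\le L^{3/2}$,
we get $|\det Df^{T_{i+1}}(z)|\ge e^{-C\sqrt LP_i}$. Thus, for
infinitely many $n$, the point $z$ belongs to
\[
\bigcup_{T\le n}\big\{z':f^Tz'\in S_n,\
|\det Df^T(z')|\ge e^{-C\sqrt Ln}\big\}.
\]
As $f$ is injective, this set has area at most
$C(n+1)e^{C\sqrt Ln-\kappa Ln/3}$. These bounds are summable, and the
Borel--Cantelli lemma finishes the proof.
\end{proof}

\subsection{Hyperbolic times}

Put $r_0=\delta^{3/2}$. A \emph{disc} is a horizontal $C^{1,1}$ curve of
curvature at most $1$ over an $x$-interval of length $2r_0$. It is
\emph{regular} if its tangent vectors are $k$-regular for every $k$. The
pairs $(a,D)$, with $a\in E$ and $D$ a regular disc for $f_a$, form a
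compact set in the $C^1$ topology.

Let $\gamma$ be a horizontal curve of curvature at most $1$, with
tangent vector $v$ at $z$. Call $q$ a \emph{hyperbolic time} of $z$ if
\[
\Phi(j)=\log|v_j|-j(\log2-\sqrt\beta)-2C_0\sum_{i<j}\ell(z_i)
\]
attains its maximum over $[0,q]$ at $q$. Let $\cH_q\subset\gamma$ be the
set of such points. We have
$\Phi(j+1)-\Phi(j)\le\sqrt\beta-C_0\ell(z_j)$, and fairness at time $n$
gives $\Phi(n)-\Phi(0)\ge n\sqrt\beta/2$. So a point fair at time $n$
has at least $n/2$ hyperbolic times in $[1,n]$. On $\cH_q$, for
$j\le q$,
\begin{equation}\label{eq:hyp}
\Big|\log\frac{|v_q|}{2^j|v_{q-j}|}\Big|\le\sqrt\beta\,j,\qquad
\sum_{i=1}^j\ell(z_{q-i})\le\sqrt\beta\,j.
\end{equation}

\begin{lemma}\label{le:predisc}
Let $q\ge1$ and let $z\in\cH_q$ be at distance at least $(3/5)^q$ from
the ends of $\gamma$. Then $f^q$ maps an arc around $z$, called a
\emph{pre-disc}, onto a disc centered at $z_q$, with distortion at most
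$2$. On this arc \eqref{eq:hyp} holds with $1$ added to the right sides.
\end{lemma}

\begin{proof}
Grow the arc around $z$ as long as the relaxed inequalities hold and its
image lies over $[x_q-r_0,x_q+r_0]$. At time $q-j$, $j\ge1$, it has
length at most $Cr_0(3/5)^j$ and distance at least
$c\delta e^{-\sqrt\beta j}$ from $\{x=0\}$. By the second recursion in
\eqref{eq:wedge}, its curvature at that time is at most
$Ce^{C\sqrt\beta j}$, and its slope and curvature at time $q$ are
$O(b)$. So at time $q-j$ the logarithm of the one-step expansion has
Lipschitz constant $Ce^{C\sqrt\beta j}$ along the arc. Summing over $j$,
the left sides of \eqref{eq:hyp} vary by at most $Cr_0/\delta<1/2$. The
relaxed inequalities therefore remain strict, and the arc grows until
its image is a disc.
\end{proof}

These discs are $q$-regular, and $f^{-j}$ contracts them by
$C(3/5)^j$ for $j\le q$.

\subsection{The physical measure is an SRB measure}

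We use two facts from Pesin theory for an ergodic hyperbolic measure of
a smooth flow \cite{PS}. Almost every point has a stable manifold,
consisting of the points exponentially asymptotic to it. The holonomy
along these manifolds between transversals is absolutely continuous. On
a Pesin block, its Jacobian is uniformly bounded for $C^1$-close
transversals.

Say that an ergodic hyperbolic SRB measure $\mu$ of the flow
\emph{owns} a regular disc $D$ if almost every point of $D$ is typical
for $\mu$. By this we mean that the point lies in $\supp\mu$ and in a
Pesin block, and is generic for $\mu$ and for the corresponding
$f$-invariant measure.

\begin{proposition}\label{pr:SRB}
Let $\gamma$ be a horizontal curve of curvature at most $1$, and let
$S\subset\gamma$ be a set of fair points of positive length. There is an
ergodic hyperbolic SRB measure $\mu$ which owns a regular disc and such
that $S\cap B(\mu)$ has positive length.
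\end{proposition}

\begin{proof}
We may assume that $S$ is compact, avoids the ends of $\gamma$, and
consists of points fair at all times beyond a fixed one. Let $\nu$ be a
limit point of $\frac1n\sum_{q<n}f_*^q\Leb_S$. Then
$\int\ell\,d\nu<\infty$. So $\nu\{x=0\}=0$, the measure $\nu$ is
$f$-invariant, and the return time is $\nu$-integrable.

For each large $q$ choose disjoint pre-discs around points of
$S\cap\cH_q$, of total length at least $\frac13\Leb(S\cap\cH_q)$. They
lie in a shrinking neighborhood of $S$, so their part outside $S$ has
length $\epsilon_q\to0$. Discard those in which $S$ has density less
than $1-\sqrt{\epsilon_q}$. This removes a length of at most
$\sqrt{\epsilon_q}$. Since hyperbolic times have frequency at least
$1/2$, the remaining total lengths have Ces\`aro averages bounded away
from zero.

Push forward, average, and pass to a subsequence. By bounded distortion
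we obtain a nonzero measure
\[
\nu'=\int\Leb_D\,d\pi(D)\le C\nu.
\]
Each $D$ here is a regular disc, is contracted exponentially by the
backward iterates, and is a $C^1$ limit of discs in which the images
$f^q(S)$ have density tending to $1$.

Backward time averages are constant on each $D$. So $\pi$-almost every
disc belongs to a single ergodic component of $\nu$. Disintegrating the
inequality $\nu'\le C\nu$, we find an ergodic component $\nu_*$ which
dominates a nonzero mixture of length measures on such discs. It has a
positive exponent. By \eqref{eq:hyp}, $\int\ell\,d\nu_*\le\sqrt\beta$.
So $\int\log|\det Df|\,d\nu_*<0$, and the other exponent is negative.

The normalized suspension $\mu$ of $\nu_*$ is thus ergodic and
hyperbolic. The discs lie in its weak unstable manifolds. So its
unstable conditional measures have a nonzero absolutely continuous part,
and by ergodicity $\mu$ is SRB. It owns almost every disc $D$ of the
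mixture. By absolute continuity, $B(\mu)$ meets every disc close to $D$
in a set whose length is bounded below. Hence $B(\mu)$ meets some
$f^q(S)$, and so $S$, in a set of positive length.
\end{proof}

\subsection{Uniqueness, basin and support}

\begin{lemma}\label{le:cross}
Some iterate of every disc contains a horizontal curve over
$[-3/4,3/4]$.
\end{lemma}

\begin{proof}
At each step remove the strip $\{|x|<\delta^2\}$, keep the longer piece,
and apply $f$. Recall that $\delta^2$ is much smaller than $r_0$. If the
curve misses the strip, its length is multiplied by at least $1.9$.
Otherwise the factor is at least $0.9$, and the image has an endpoint
near $x=\pm1$. The lengths cannot grow forever, so the strip is
eventually met at two consecutive steps. The curve then covers
$[0.1,0.9]$ or $[-0.9,-0.1]$, and its image covers $[-3/4,3/4]$.
\end{proof}

\begin{proposition}\label{pr:unique}
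Only one ergodic hyperbolic SRB measure owns a regular disc.
\end{proposition}

\begin{proof}
Let $\mu,\mu'$ be two such measures. Lemma~\ref{le:cross} gives
horizontal curves $\gamma,\gamma'$ over $[-3/4,3/4]$, almost all of
whose points are typical for $\mu$ and $\mu'$ respectively. Both lie in
$\{|y|\le Cb\}$.

The part of $\gamma$ over $[1/4,1/2]$ contains a set of positive length
of points which are fair at \emph{every} time $n\ge1$. Indeed, the sets
$\cT_j$ have small total length since $L$ is large. The bounds
\eqref{eq:fair} have a small sum over $n\ge n_*$, for some $n_*$
depending only on $\beta$ and $C_0$. The points which enter the zone
before time $n_*$ have length at most $C^{n_*}\delta$, and the others
are fair at all times up to $n_*$.

Along the orbit of such a point, $Df$ is upper triangular in the
orthonormal frames defined by the vectors $v_j$. Over the times
$i,\dots,j-1$, the product of the first diagonal entries is at least
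$2^{j-i}e^{-C\beta j}$. The product of the second ones is at most
$(Cb)^{j-i}e^{C\beta j}$ in absolute value. The $C^2$ norm of $f$ is at
most $Ce^{C\beta j}$ on the ball of radius $c\delta e^{-\beta j}$ about
$z_j$. Perron's method, in the space of sequences of displacements of
order $2^{-j}$, therefore gives a stable curve through the point. It is
a graph over a $y$-interval of radius $c\delta$, with slope at most $C$.

Since $b$ is much smaller than $\delta$, all these stable curves cross
$\gamma'$ transversely. By absolute continuity, $B(\mu)\cap\gamma'$ has
positive length. Hence $\mu=\mu'$.
\end{proof}

Denote this measure by $\mu_a$; it exists by Propositions
\ref{pr:aefair} and~\ref{pr:SRB}. By Propositions~\ref{pr:SRB}
and~\ref{pr:unique}, almost every fair point of any horizontal curve of
curvature at most $1$ lies in $B(\mu_a)$. In particular,
\begin{equation}\label{eq:discbasin}
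\text{almost every point of every regular disc lies in }B(\mu_a).
\end{equation}
By Fubini's theorem and Proposition~\ref{pr:aefair}, so does almost
every point of $\Sigma$, and hence of $U$. Finally, $\supp\mu_a$ is
closed and invariant and contains a disc. By Lemma~\ref{le:cross} it
meets $\{x=0\}\subset W^s(\sigma_a)$, so it contains $\sigma_a$. This
proves items (i)--(iii) of Definition~\ref{def:stoch}.

\section{Proof of statistical stability}\label{sec:stability}

In this section the constants $C',c'>0$ may depend on the family, but
not on $a\in E$. Let $\nu_a$ be the $f_a$-invariant probability whose
suspension is $\mu_a$. A \emph{regular mixture} is a measure
$\int\Leb_D\,d\pi(D)$ over regular discs for $f_a$. By compactness, a
limit of regular mixtures of bounded mass is a regular mixture for the
limit parameter. By \eqref{eq:fair}, all iterates of $F$ are continuous
almost everywhere with respect to a regular mixture. So push-forwards
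pass to such limits.

\begin{lemma}\label{le:tower}
For each $a\in E$ there is a regular mixture $\lambda_a$ of mass at most
$C'$ such that, for every $n$,
\[
\nu_a\le\sum_{i=0}^n(f_a^i)_*\lambda_a+\varrho_{a,n},
\]
where $\varrho_{a,n}$ is a positive measure of mass at most $C'e^{-c'n}$.
\end{lemma}

\begin{proof}
Let $D$ be a disc owned by $\mu_a$. Then $\nu_a$ is the limit of the
averages of $f_*^j\Leb_D$, normalized. For a point of $D$ and a time
$j$, let $q\le j$ be its last hyperbolic time, and put $i=j-q$. If
$i\ge1$, the vector $v_q$ is not fair at time $i$. Otherwise there would
be a hyperbolic time in $(q,j]$.

Let $\cH_q'$ be the set of points of $\cH_q$ at distance at least
$(3/5)^q$ from the ends of $D$. Almost every point has infinitely many
hyperbolic times, and lies in $\cH_q\setminus\cH_q'$ for only finitely
many $q$. So the sets $\cH_q\setminus\cH_q'$ and the time $q=0$ do not
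contribute to the limit.

Cover $\cH_q'$ by pre-discs with bounded multiplicity. Their images are
regular discs, since $D$ is regular. By bounded distortion,
$f_*^q\Leb_{\cH_q'}$ is dominated by a regular mixture $\lambda^{(q)}$
of mass at most $C'$. By \eqref{eq:fair}, the vectors not fair at time
$i$ have $\lambda^{(q)}$-measure at most $C'e^{-c'i}$. Use this bound
for $i>n$, and the bound $f_*^i\lambda^{(q)}$ for $i\le n$. Then average
over $q$ and pass to a limit.
\end{proof}

Apply Proposition~\ref{pr:LD} to regular discs, with time $n+1$ and
$R=n$. Together with Lemma~\ref{le:tower} it gives
\begin{equation}\label{eq:tail}
\nu_a\{|x|<e^{-Cn}\}\le C'e^{-c'n}\qquad(a\in E,\ n\ge1).
\end{equation}
So the return times are uniformly integrable.

Let $a_k\to a$ in $E$, and pass to a subsequence along which
$\nu_{a_k}\to\nu$ and $\lambda_{a_k}\to\lambda$. By \eqref{eq:tail},
$\nu$ is $f_a$-invariant and $\mu_{a_k}$ converges to the normalized
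suspension $\mu$ of $\nu$. By Lemma~\ref{le:tower}, for every $n$ the
measure $\nu$ is dominated by $\sum_{i\le n}(f_a^i)_*\lambda$ up to a
measure of mass $C'e^{-c'n}$.

Now $\lambda$ is a regular mixture for $f_a$, so by
\eqref{eq:discbasin} it is carried by $B(\mu_a)$. Letting $n\to\infty$,
we see that $\nu$ and $\mu$ are carried by $B(\mu_a)$ as well. An
invariant probability measure carried by $B(\mu_a)$ equals $\mu_a$, by
Birkhoff's theorem. Hence $\mu_{a_k}\to\mu_a$. This is item (iv) of
Definition~\ref{def:stoch}, and Theorem~\ref{thm:A} is proved. \qed

\begin{thebibliography}{99}

\bibitem{ABV} J. F. Alves, C. Bonatti and M. Viana. SRB measures for
partially hyperbolic systems whose central direction is mostly
expanding. \emph{Invent. Math.} 140 (2000).

\bibitem{ACF} J. F. Alves, M. Carvalho and J. M. Freitas. Statistical
stability for H\'enon maps of the Benedicks--Carleson type.
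\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 27 (2010).

\bibitem{AK} J. F. Alves and M. A. Khan. Statistical instability for
contracting Lorenz flows. \emph{Nonlinearity} 32 (2019).

\bibitem{AS} J. F. Alves and M. Soufi. Statistical stability and limit
laws for Rovella maps. \emph{Nonlinearity} 25 (2012).

\bibitem{Ar} V. Araujo. On the statistical stability of families of
attracting sets and the contracting Lorenz attractor. arXiv:2006.12157.

\bibitem{AP09} V. Ara\'ujo and M. J. Pacifico. Physical measures for
infinite-modal maps. \emph{Fund. Math.} 203 (2009).

\bibitem{AP10} V. Ara\'ujo and M. J. Pacifico.
\emph{Three-dimensional flows}. Springer, 2010.

\bibitem{APPV} V. Ara\'ujo, M. J. Pacifico, E. R. Pujals and M. Viana.
Singular-hyperbolic attractors are chaotic.
\emph{Trans. Amer. Math. Soc.} 361 (2009).

\bibitem{ACT} A. Arneodo, P. Coullet and C. Tresser. Possible new
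strange attractors with spiral structure. \emph{Comm. Math. Phys.} 79
(1981).

\bibitem{BC} M. Benedicks and L. Carleson. The dynamics of the H\'enon
map. \emph{Ann. of Math.} 133 (1991).

\bibitem{BV} M. Benedicks and M. Viana. Solution of the basin problem
for H\'enon-like attractors. \emph{Invent. Math.} 143 (2001).

\bibitem{BY} M. Benedicks and L.-S. Young. Sinai--Bowen--Ruelle measures
for certain H\'enon maps. \emph{Invent. Math.} 112 (1993).

\bibitem{Ca} T. Caby. Existence of SRB measures for some R\"ossler
systems. arXiv:2611.23279.

\bibitem{Ho} A. J. Homburg. Periodic attractors, strange attractors and
hyperbolic dynamics near homoclinic orbits to saddle-focus equilibria.
\emph{Nonlinearity} 15 (2002).

\bibitem{IY} Yu. S. Ilyashenko and S. Yu. Yakovenko. Finitely-smooth
normal forms of local families of diffeomorphisms and vector fields.
\emph{Russian Math. Surveys} 46 (1991).

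\bibitem{Me} R. J. Metzger. Sinai--Ruelle--Bowen measures for
contracting Lorenz maps and flows.
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 17 (2000).

\bibitem{MV} L. Mora and M. Viana. Abundance of strange attractors.
\emph{Acta Math.} 171 (1993).

\bibitem{MPP} C. A. Morales, M. J. Pacifico and E. R. Pujals. Robust
transitive singular sets for 3-flows are partially hyperbolic attractors
or repellers. \emph{Ann. of Math.} 160 (2004).

\bibitem{OS} I. M. Ovsyannikov and L. P. Shilnikov. On systems with a
saddle-focus homoclinic curve. \emph{Mat. Sb.} 130 (1986).

\bibitem{PRV} M. J. Pacifico, A. Rovella and M. Viana. Infinite-modal
maps with global chaotic behavior. \emph{Ann. of Math.} 148 (1998).

\bibitem{PS} C. Pugh and M. Shub. Ergodic attractors.
\emph{Trans. Amer. Math. Soc.} 312 (1989).

\bibitem{PRH} E. R. Pujals and F. Rodriguez Hertz. Critical points for
surface diffeomorphisms. \emph{J. Mod. Dyn.} 1 (2007).

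\bibitem{PR} A. Pumari\~no and J. A. Rodr\'{\i}guez. \emph{Coexistence
and persistence of strange attractors}. Lecture Notes in Math. 1658,
Springer, 1997.

\bibitem{Ro} A. Rovella. The dynamics of perturbations of the
contracting Lorenz attractor. \emph{Bol. Soc. Brasil. Mat.} 24 (1993).

\bibitem{Sh} L. P. Shilnikov. A case of the existence of a denumerable
set of periodic motions. \emph{Soviet Math. Dokl.} 6 (1965).

\bibitem{Ta} H. Takahasi. Abundance of non-uniform hyperbolicity in
bifurcations of surface endomorphisms. \emph{Tokyo J. Math.} 34 (2011).

\bibitem{Tk} F. Takens. Partially hyperbolic fixed points.
\emph{Topology} 10 (1971).

\bibitem{TS} D. V. Turaev and L. P. Shilnikov. An example of a wild
strange attractor. \emph{Sb. Math.} 189 (1998).

\bibitem{WY} Q. Wang and L.-S. Young. Toward a theory of rank one
attractors. \emph{Ann. of Math.} 167 (2008).

\end{thebibliography}

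\end{document}
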